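\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BM}{\mathcal{BM}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\allowdisplaybreaks
\begin{document}

\title[Crossing and non-product flag symbols]{Multi-parameter Fourier multipliers with crossing and non-product flag symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study H\"older type estimates for multi-parameter flag multipliers when the flag changes from one parameter to another, and when the symbol is not of product form.

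We prove that every tensor product of flag paraproducts, of any complexity and with unrelated flags in the different parameters, is bounded on the Triebel--Lizorkin spaces $\dot F^0_{p,q}$ for all $q<2$ (Theorem \ref{tensor}). For the crossing trilinear operator left open by Lu, Pipher and Zhang, two of the three inputs may be taken in $L^p$ (Theorem \ref{cross}). The endpoint $q=2$, where all inputs are in $L^p$, is not reached.

For trilinear flag symbols which are not of product form we prove the $L^p$ estimates, in any number of parameters, provided the symbol has finite $q$-variation in the inner scales. This condition suffices exactly when $q<2$ (Theorem \ref{nonprod}). The main tool is a variational inequality over arbitrary families of disjoint boxes of scales.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal M(\R^n)$ be the class of functions $m$, smooth off the origin, with $|\partial^\alpha m(\xi)|\lesssim_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$. For $\xi=(\xi^1,\dots,\xi^n)\in(\R^d)^n$ put $\xi_i=(\xi_i^1,\dots,\xi_i^n)$, and let $\BM$ be the class of $d$-parameter symbols, defined by
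\[
|\partial_{\xi_1}^{\alpha_1}\cdots\partial_{\xi_d}^{\alpha_d}m(\xi)|\lesssim_\alpha\prod_{i=1}^d|\xi_i|^{-|\alpha_i|}.
\]
A bounded symbol $m$ acts on Schwartz functions on $\R^d$ by
\[
T_m(f_1,\dots,f_n)(x)=\int m(\xi)\hat f_1(\xi^1)\cdots\hat f_n(\xi^n)e^{2\pi ix\cdot(\xi^1+\dots+\xi^n)}d\xi .
\]
Throughout, $1<p_1,\dots,p_n<\infty$ and $1/r=1/p_1+\dots+1/p_n$. For $n=3$ we write $\xi,\eta,\zeta$ for the frequencies and $f,g,h$ for the functions. The basic result is the Coifman--Meyer theorem and its multi-parameter form.

\begin{theorem}[\cite{CM,GT,KS,MPTT1,MPTT2}]
If $m\in\BM$, then $T_m$ maps $L^{p_1}\times\dots\times L^{p_n}$ to $L^r$.
\end{theorem}

Muscalu \cite{Mu,Mu2} introduced the one-parameter \emph{flag symbols}
\begin{equation}\label{flag}
m(\xi)=\prod_{S\subset\{1,\dots,n\}}m_S\big((\xi^l)_{l\in S}\big),\qquad m_S\in\mathcal M(\R^{|S|}),
\end{equation}
and proved the following estimate, later extended to Hardy spaces by Miyachi and Tomita \cite{MT}.

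\begin{theorem}[\cite{Mu}]
If $d=1$ and $m=m_1(\xi,\eta,\zeta)m_2(\eta,\zeta)$ with $m_1\in\mathcal M(\R^3)$ and $m_2\in\mathcal M(\R^2)$, then $T_m$ maps $L^{p_1}\times L^{p_2}\times L^{p_3}$ to $L^r$.
\end{theorem}

Lu, Pipher and Zhang \cite{LPZ} took up the same symbol with $d=2$ and $m_1,m_2\in\BM$. They reduced its boundedness to a special case, which they conjectured. Estimates for inputs of tensor product form are in \cite{LPZ,MZ}. Flag Leibniz rules, where the symbols have positive order, were proved in any number of parameters by Benea and Zhai \cite{BZ}.

Two restrictions are built into the symbol $m_1m_2$. The first is that the flag is the same in both parameters. In Appendix A of \cite{LPZ} the Leibniz rule also produces symbols of the form
\begin{equation}\label{crosssym}
m_1(\xi,\eta,\zeta)\,b(\eta_1,\zeta_1)\,c(\xi_2,\eta_2),\qquad m_1\in\BM,\quad b,c\in\mathcal M(\R^2),
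\end{equation}
in which the flags \emph{cross}: $g$ is paired with $h$ in the first variable and with $f$ in the second. There \eqref{crosssym} is grouped with $m_3(\xi,\eta)m_4(\eta,\zeta)$, where $m_3,m_4\in\BM$, and both are left open. The second restriction is the product form. It cannot simply be replaced by the differential inequalities that $m_1m_2$ satisfies, by the examples of Grafakos and Kalton \cite{GK}.

This paper deals with both restrictions. Fix an even smooth $\hat\varphi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\hat\psi(u)=\hat\varphi(u)-\hat\varphi(2u)$. For $k\in\Z^d$ let $\Delta_k$ have symbol $\prod_i\hat\psi(2^{-k_i}\xi_i)$. The norm of the product Triebel--Lizorkin space $\dot F^0_{p,q}$ is
\[
\|f\|_{p,q}=\Big\|\Big(\sum_{k\in\Z^d}|\Delta_kf|^q\Big)^{1/q}\Big\|_p .
\]
It decreases as $q$ increases, and $\|f\|_{p,2}\sim\|f\|_p$.

\begin{theorem}\label{tensor}
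Let $n\ge2$, $d\geq1$ and $m(\xi)=m^1(\xi_1)\cdots m^d(\xi_d)$, where $m^1,\dots,m^d$ are arbitrary flag symbols \eqref{flag}. Then for every $1<q<2$,
\[
\|T_m(f_1,\dots,f_n)\|_r\lesssim\|f_1\|_{p_1}\prod_{l=2}^n\|f_l\|_{p_l,q}.
\]
\end{theorem}

To treat symbols that are not products we need a variation norm. A \emph{box} is a product of finite intervals in $\Z^d$. For an array $F=(F_k)_{k\in\Z^d}$ with values in a normed space, put
\[
F[R]=\sum_{k\in R}F_k,\qquad V_q(F)=\sup\Big(\sum_{\nu}\|F[R_\nu]\|^q\Big)^{1/q},
\]
the supremum being over all finite families of pairwise disjoint boxes. This is the controlled $q$-variation \cite{FV} of the partial sums of $F$. Let $\nabla$ be the composition of the $d$ differences $a_k\mapsto a_k-a_{k+e_i}$.

\begin{definition}
Let $\Psi(v,w)=\hat\varphi(v)\hat\varphi(w)-\hat\varphi(2v)\hat\varphi(2w)$. Put $\chi_t=\hat\psi$ for $t>-10$, $\chi_{-10}=\hat\varphi$, and $\chi_t=0$ for $t<-10$. For a trilinear symbol $m_1$ and $j,k\in\Z^d$ let
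\[
\mu_{j,k}(\xi,\eta,\zeta)=m_1(2^j\xi,2^k\eta,2^k\zeta)\prod_{i=1}^d\chi_{j_i-k_i}(\xi_i)\Psi(\eta_i,\zeta_i),
\]
where $2^j\xi=(2^{j_i}\xi_i)_i$. With $L=L(d)$ a large integer, we set
\[
\|m_1\|_{\mathcal F_q}=\sup_jV_q\big(\nabla\mu_{j,\cdot}\big),
\]
the array $k\mapsto\mu_{j,k}$ being regarded as $C^L$-valued.
\end{definition}

No regularity in the outer scale $j$ is asked for. Every $m_1\in\BM$ has finite $\mathcal F_1$ norm, since then $\|(\nabla\mu_{j,\cdot})_k\|_{C^L}\lesssim\prod_i2^{-|j_i-k_i|}$.

\begin{theorem}\label{nonprod}
Let $d\ge1$, $1\le q<2$, and let $m_2(\eta,\zeta)$ belong to $\BM$. Then
\begin{equation}\label{np}
\|T_{m_1m_2}(f,g,h)\|_r\lesssim\|m_1\|_{\mathcal F_q}\|f\|_{p_1}\|g\|_{p_2}\|h\|_{p_3}.
\end{equation}
For $q\ge2$ this fails for all exponents, even when $m_2=1$.
\end{theorem}

The case $m_1\in\BM$, $d=2$, is the estimate conjectured in \cite{LPZ}. Theorem \ref{nonprod} goes past it by letting the symbol oscillate in the inner scales, differently for each outer scale. In this it resembles the multiplier theorem of Coifman, Rubio de Francia and Semmes \cite{CRS}. Combining the two methods improves Theorem \ref{tensor} for the operator of \cite{LPZ}.

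\begin{theorem}\label{cross}
Let $d=2$ and let $m$ be given by \eqref{crosssym}. Then for every $1<q<2$,
\begin{equation}\label{cr}
\|T_m(f,g,h)\|_r\lesssim\|f\|_{p_1}\|g\|_{p_2,q}\|h\|_{p_3}.
\end{equation}
\end{theorem}

The next result shows that the two symbols grouped together in \cite{LPZ} behave differently. It also shows that tensor product structure does not by itself give boundedness.

\begin{proposition}\label{counter}
Let $d=2$, and let the exponents be arbitrary.
\begin{itemize}
\item[(a)] For no $q>1$ does \eqref{cr} hold uniformly for the symbols $m_3(\xi,\eta)m_4(\eta,\zeta)$ with $m_3,m_4$ in a bounded subset of $\BM$.
\item[(b)] There is $b\in\mathcal M(\R^2)$ such that the multiplier with symbol $b(\eta_1,\zeta_1)\operatorname{sgn}(\xi_2+\eta_2)$ does not map $L^{p_1}\times L^{p_2}\times L^{p_3}$ to $L^r$.
\end{itemize}
\end{proposition}

\begin{remark}
We do not prove Theorems \ref{tensor} and \ref{cross} for $q=2$, and we have no counterexample there. Thus the pure $L^p$ estimate for \eqref{crosssym} remains open. Our argument uses Young's inequality, which needs one of any two interacting functions to have finite variation of order below $2$.
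\end{remark}

All the positive results rest on the following inequality. Call a finitely supported array of Schwartz functions $F_k$ \emph{lacunary in the directions} $I\subset\{1,\dots,d\}$ if, for a fixed $A$, the spectrum of $F_k$ lies in $\{A^{-1}2^{k_i}\le|\xi_i|\le A2^{k_i}\text{ for }i\in I\}$.

\begin{theorem}\label{var}
Let $F$ be lacunary in all directions, $\rho>2$ and $0<s<\infty$. Then
\[
\|V_\rho(F)\|_s\lesssim\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_s .
\]
\end{theorem}

For $d=1$ this is a form of L\'epingle's inequality \cite{Le,JSW}, and variational estimates for one-parameter paraproducts are due to Do, Muscalu and Thiele \cite{DMT}. In several parameters the maximal inequality follows by iteration \cite{Ca}, and oscillation inequalities are available \cite{MSW}. Iteration does not control $V_\rho$, because the boxes depend on all the variables. We deal with this by rounding each box to one that is already known at a stopping time, and by comparing the rounding errors with the terminal value of the martingale.

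Section \ref{prelim} fixes notation and proves an iterated Young inequality. Section \ref{mart} contains the martingale estimate, and Section \ref{secvar} deduces Theorem \ref{var}. Theorems \ref{tensor}, \ref{nonprod} and \ref{cross} are proved in Sections \ref{sectensor}, \ref{secnp} and \ref{seccross}. The counterexamples are in the appendices.

\section{Notations and preliminaries}\label{prelim}

The strong maximal operator is denoted by $M$, and $k_I=(k_i)_{i\in I}$. In proving multiplier estimates we may assume that the Fourier transforms of the inputs have compact support away from the coordinate hyperplanes. The general case follows by truncating the Littlewood--Paley series and using Fatou's lemma. All sums over scales are then finite.

\begin{definition}
A \emph{bump family} is a family of multipliers $\Theta_k$ with symbols $\prod_i\theta_{i,k_i}(2^{-k_i}\xi_i)$, where the $\theta_{i,k_i}$ are smooth, supported in a fixed compact set and bounded in $C^2$. It is \emph{lacunary in direction} $i$ if the $\theta_{i,k_i}$ vanish on a fixed neighborhood of $0$.
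\end{definition}

We have $|\Theta_kf|\lesssim Mf$. If the family is lacunary in the directions $I$, the Fefferman--Stein and Littlewood--Paley inequalities give
\begin{equation}\label{hybrid}
\Big\|\Big(\sum_{k_I}\sup_{k_{I^c}}|\Theta_kf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\qquad1<p<\infty,
\end{equation}
with a constant that is polynomial in the $C^2$ bounds.

We write $A_p$ for the Muckenhoupt classes defined by rectangles. Such weights are uniformly $A_p$ in each group of variables, and the Fefferman--Stein inequality holds for them. We use two extrapolation theorems for families of pairs $(F,G)$ of nonnegative functions \cite[Chapter 3]{CMP}.
\begin{itemize}
\item[(E1)] If $\|F\|_{L^2(w)}\lesssim\|G\|_{L^2(w)}$ for all $w\in A_2$, then the same holds in $L^p(w)$ for $1<p<\infty$ and $w\in A_p$.
\item[(E2)] If $\|F\|_{L^1(w)}\lesssim\|G\|_{L^1(w)}$ for all $w\in A_\infty$, then
\[
\Big\|\Big(\sum_jF_j^t\Big)^{1/t}\Big\|_{L^s(w)}\lesssim\Big\|\Big(\sum_jG_j^t\Big)^{1/t}\Big\|_{L^s(w)}
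\]
for $0<s,t<\infty$ and $w\in A_\infty$.
\end{itemize}

Let $W_N(F)$ be defined like $V_2(F)$, but with at most $N$ boxes. Among the numbers $|F[R_\nu]|$ the $N$th largest is at most $N^{-1/2}W_N(F)$. Hence
\begin{equation}\label{VW}
V_\rho(F)\le\sum_{j\ge0}2^{j(1/\rho-1/2)}W_{2^j}(F).
\end{equation}
Minkowski's inequality gives
\begin{equation}\label{slice}
V_\rho(F)\le\sum_{k_I}V_\rho\big(k_{I^c}\mapsto F_k\big).
\end{equation}

Say that $\Gamma\subset\Z^n$ is \emph{$\kappa$-ordered}, where $\kappa\geq1$ is an integer, if it is defined by conditions $k^l-k^{l'}\le c$ with $|c|\le\kappa$. The next lemma iterates Young's inequality \cite{Yo}; compare \cite{To}.

\begin{lemma}\label{young}
Let $\Gamma_1,\dots,\Gamma_d\subset\Z^n$ be $\kappa$-ordered. Let $1\le q_l<\infty$, with $1/q_l+1/q_{l'}>1$ whenever $l\ne l'$. For finitely supported arrays $F^1,\dots,F^n$ on $\Z^d$,
\[
\Big|\sum_{(k_i^1,\dots,k_i^n)\in\Gamma_i,\ 1\le i\le d}F^1_{k^1}\cdots F^n_{k^n}\Big|\lesssim\kappa^{nd}\prod_lV_{q_l}(F^l).
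\]
If $F^l$ is a tensor product of sequences, $V_{q_l}(F^l)$ may be replaced by the product of their variations.
\end{lemma}

\begin{proof}
First let $d=1$, but let the $F^l$ take values in Banach spaces, and replace the product by an $n$-linear form of norm one. Arrange $k^1,\dots,k^n$ in increasing order, breaking ties by the index. Record the consecutive gaps, without distinguishing among gaps larger than $\kappa$. There are $O(\kappa^n)$ patterns, and each lies inside or outside $\Gamma_1$. After relabeling and shifting the indices, a pattern prescribes for each $l$ either $k^l=k^{l+1}$ or $k^l<k^{l+1}$. Accordingly put $G^1=F^1$ and
\[
G^{l+1}_k=G^l_k\otimes F_k^{l+1}\qquad\text{or}\qquad G_k^{l+1}=\sum_{k'<k}G^l_{k'}\otimes F^{l+1}_k ,
\]
with the projective tensor norm. We claim that $V_{q_{l+1}}(G^{l+1})\lesssim V_{q_l}(G^l)V_{q_{l+1}}(F^{l+1})$. In the first case this is H\"older's inequality. In the second, Young's inequality, whose proof is valid in Banach spaces, gives
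\[
\|G^{l+1}[I]\|\lesssim V_{q_l}(G^l)\,V_{q_{l+1}}(F^{l+1}1_I)
\]
for every interval $I$, and we sum the $q_{l+1}$th powers over disjoint intervals. The claim bounds $\|\sum_kG^n_k\|$, as required.

Applying this in one direction after another proves the lemma with iterated variation norms. These are at most $V_{q_l}$, and they are multiplicative on tensor products.
\end{proof}

\section{A variational estimate for multiple martingales}\label{mart}

Let $E^i_k$ be the conditional expectation in $x_i$ with respect to the dyadic intervals of length $2^{-k}$, and let $D_k=\prod_i(E^i_{k_i}-E^i_{k_i-1})$. In this section $g[R]$, $W_N(g)$ and $V_\rho(g)$ refer to the array $(D_kg(x))_k$.

\begin{proposition}\label{martprop}
For $w\in A_2$ and $N\ge2$,
\[
\|W_N(g)\|_{L^2(w)}\lesssim(\log N)^{2d}\|g\|_{L^2(w)} .
\]
Hence, by \eqref{VW}, $\|V_\rho(g)\|_{L^2(w)}\lesssim\|g\|_{L^2(w)}$ for $\rho>2$.
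\end{proposition}

We use induction on $d$. For $d=0$ there is a single box and nothing to prove. We may take $g$ to be a real finite combination of Haar functions with scales in $\{1,\dots,J\}^d$, and consider only boxes in this cube. Write points as $(x,y)$ with $y=x_d$. Put $g_s=E^d_sg$ and $d_s=g_s-g_{s-1}$, so that $g_0=0$ and $g_J=g$. The letter $B$ denotes boxes in $\Z^{d-1}$, and $g_s[B]$, $W'_N$, $V'_4$ refer to the variable $x$. Let $K=N^2$ and
\[
Z=\max_sV_4'(g_s),\qquad Y^2=Z^2+W_K'(g)^2+\sum_sW_K'(d_s)^2 .
\]
Since $V_4'$ is a seminorm, $Z\le M(V_4'(g))$. The induction hypothesis and the weighted square function estimate in $y$ give
\begin{equation}\label{Ybound}
\|Y\|_{L^2(w)}\lesssim(\log N)^{2d-2}\|g\|_{L^2(w)} .
\end{equation}
Also $W_N(g)\le2\sqrt NZ$, so we may assume that $N$ is large.

Fix $x$, and write $w$ for the measure $w(x,y)dy$. For each $\lambda>0$ we shall find a set $\Omega_\lambda\subset\R$ such that
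\begin{gather}
w(\Omega_\lambda)\lesssim K^{-3}w\{Z>\lambda/(8K)\},\label{small}\\
W_N(g)\lesssim(\log N)^2\lambda\quad\text{on }\{Y\le\lambda\}\setminus\Omega_\lambda.\label{goodset}
\end{gather}
Apply this on $\{\lambda/2<Y\le\lambda\}$ for dyadic $\lambda$, using $W_N(g)\le2\sqrt N\lambda$ on $\Omega_\lambda$. We get
\[
\int W_N(g)^2dw\lesssim(\log N)^4\int Y^2dw+NK^{-1}\int Z^2dw .
\]
Integration in $x$ and \eqref{Ybound} then finish the proof.

\subsection{Stopping times and partitions}
Put $\tau_0=0$. For $1\le a\le K$ let $\tau_a$ be the first $s>\tau_{a-1}$ with
\begin{equation}\label{jump}
W_1'(g_s-g_{\tau_{a-1}})>\lambda/\sqrt N,
\end{equation}
and let $\tau_a=J$ if there is none. Put $\tau_{K+1}=J$. These are stopping times in $y$.

Fix a direction $j<d$. Call an interval $C\subset\{1,\dots,J\}$ \emph{flat} for $g_s$ if $|g_s[B]|\le K^{-1/2}V'_4(g_s)$ for every box $B$ whose $j$th side lies in $C$. Scan from the left, taking alternately the longest flat interval, which may be empty, and the next single point. Each such pair contains the $j$th side of a box that violates the inequality. These boxes are disjoint, so there are fewer than $K^2$ pairs. We obtain a partition into at most $2K^2$ intervals, each flat or a singleton.

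Let $\cP^j_a$ be the common refinement of these partitions for $g_{\tau_0},\dots,g_{\tau_a}$. It has at most $4K^3$ intervals, which we call cells, and it is known at time $\tau_a$. An \emph{$a$-box} is a box whose $j$th side is a union of cells of $\cP_a^j$ for every $j$. There are $K^{O(d)}$ of them. A box is \emph{$a$-thin} if, for some $j$, its $j$th side is a proper subset of a cell of $\cP^j_a$. Such a cell is not a singleton, so
\begin{equation}\label{thin}
|g_{\tau_a}[B]|\le K^{-1/2}Z\quad\text{if $B$ is $a$-thin.}
\end{equation}
By trimming one side at a time, we write any box $B$ as the disjoint union of an $a$-box $B^{(a)}$, possibly empty, and at most $2(d-1)$ boxes that are $a$-thin.

\subsection{The exceptional set}
For a dyadic martingale $F$ with maximal function $F^*$ and square function $SF$, we have
\begin{equation}\label{cww}
w\{F^*>2\mu,\ SF\le\gamma\mu\}\lesssim e^{-c/\gamma^2}w\{F^*>\mu\}.
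\end{equation}
This is the inequality of Chang, Wilson and Wolff \cite{CWW}, applied on each maximal interval of $\{F^*>\mu\}$ and combined with the $A_\infty$ property of $w$.

Enumerate the $a$-boxes using only information known at time $\tau_a$. For $a<a'\le K+1$ and for the $\nu$th $a$-box $B$, the function $F=g_{\tau_{a'}}[B]-g_{\tau_a}[B]$ is the terminal value of a martingale with differences $1_{\tau_a<s\le\tau_{a'}}d_s[B]$. Moreover $F^*\le2Z$. There are $K^{O(d)}$ such martingales.

Let $\Omega_\lambda$ be the set where $Z\le\lambda$ and one of them satisfies $|F|>\Lambda SF+\lambda/K$. At such a point there is a dyadic $\mu\in(\lambda/(4K),\lambda)$ with $2\mu<F^*\le4\mu$, and then $SF\le4\mu/\Lambda$. So \eqref{cww} gives \eqref{small} if $\Lambda$ is a large multiple of $\sqrt{\log K}$.

From now on we fix $y\notin\Omega_\lambda$ with $Y\le\lambda$. For all $a<a'$ and all $a$-boxes $B$ we then have
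\begin{equation}\label{union}
|g_{\tau_{a'}}[B]-g_{\tau_a}[B]|\le\Lambda\Big(\sum_{\tau_a<s\le\tau_{a'}}|d_s[B]|^2\Big)^{1/2}+\frac\lambda K .
\end{equation}

\subsection{Boxes between stopping times}
\begin{lemma}\label{core}
Fix $t\ge0$ and write $a^-=a-2^t$. For any family of at most $K$ pairwise disjoint boxes $B\times(a^-,a]$, with $a\le K$ a positive multiple of $2^t$,
\[
\sum|g_{\tau_a}[B]-g_{\tau_{a^-}}[B]|^2\lesssim(\log K)^2\lambda^2 .
\]
\end{lemma}

\begin{proof}
Split each $B$ into $B^{(a^-)}$ and $a^-$-thin boxes. For a given $s$, at most one $a$ has $\tau_{a^-}<s\le\tau_a$, and the boxes $B$ that belong to this $a$ are disjoint. So by \eqref{union} the boxes $B^{(a^-)}$ contribute
\[
\lesssim\Lambda^2\sum_sW_K'(d_s)^2+\lambda^2\lesssim\Lambda^2\lambda^2 .
\]

There remain $O(K)$ thin boxes, so errors of size $O(K^{-1/2}\lambda)$ for each of them are harmless. Let $B'$ be one of them, with its $j$th side properly contained in the cell $C\in\cP^j_{a^-}$. By \eqref{thin} we may drop $g_{\tau_{a^-}}[B']$, and we may replace $B'$ by the $a$-box $B'^{(a)}$ in $g_{\tau_a}[B']$.

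We now use the heavy path decomposition of a tree \cite{ST}. Let $n(C)$ be the number of cells of $\cP^j_K$ in $C$. At most one cell $C^*\in\cP_a^j$ inside $C$ has $n(C^*)>n(C)/2$. It is not a singleton, for otherwise $n(C)=1$ and $C=C^*$ would be one. So $C^*$ is flat for $g_{\tau_a}$, and we may discard the part of $B'^{(a)}$ whose $j$th coordinate lies in $C^*$. At most two $a$-boxes $B''$ are left. Their $j$th sides consist of cells $C^\circ\in\cP^j_a$ with $n(C^\circ)\le n(C)/2$.

Sort the boxes $B''$ into $O(\log K)$ classes according to $j$ and $\lfloor\log_2n(C)\rfloor$. The boxes in one class are pairwise disjoint. This is clear for two boxes with the same $a$. Suppose that two boxes with the same $j$ intersect, and that they come from $(a,C)$ and $(a_1,C_1)$ with $a<a_1$. Since $a\le a_1^-$, the cell $C_1$ lies inside one of the cells $C^\circ$. Hence $n(C_1)\le n(C)/2$, and the classes are different.

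Finally, \eqref{union} with $a'=K+1$ compares $g_{\tau_a}$ with the terminal value:
\[
|g_{\tau_a}[B'']|\le|g[B'']|+\Lambda\Big(\sum_s|d_s[B'']|^2\Big)^{1/2}+\frac\lambda K .
\]
Each class has $O(K)$ disjoint boxes, so it contributes $\lesssim\Lambda^2Y^2+\lambda^2$. Summing over the classes proves the lemma.
\end{proof}

\subsection{Proof of \eqref{goodset}}
If \eqref{jump} occurred for all $a\le K$, Lemma \ref{core} with $t=0$ would give $K/N\lesssim(\log K)^2$. This is false for large $N$. So if $a(s)$ is the largest $a\le K$ with $\tau_a\le s$, then $W_1'(g_s-g_{\tau_{a(s)}})\le\lambda/\sqrt N$ for every $s$.

Take $N$ disjoint boxes $B\times(s,s']$. For each of them
\[
g[B\times(s,s']]=g_{\tau_{a(s')}}[B]-g_{\tau_{a(s)}}[B]+O(\lambda/\sqrt N).
\]
The boxes $B\times(a(s),a(s')]$ are disjoint too, because $a\in(a(s),a(s')]$ exactly when $\tau_a\in(s,s']$. As in the Rademacher--Menshov argument, split each $(a(s),a(s')]$ into dyadic intervals, at most two of each length. Applying Lemma \ref{core} for each of the $O(\log K)$ lengths gives \eqref{goodset}. This proves Proposition \ref{martprop}.\qed

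\section{Proof of Theorem \ref{var}}\label{secvar}

By (E2) it is enough to show that
\begin{equation}\label{weighted}
\int V_\rho(F)\,w\lesssim\int\Big(\sum_k|F_k|^2\Big)^{1/2}w,\qquad w\in A_\infty .
\end{equation}
Choose $\omega\in C_c^\infty(\R)$ with $\int\omega=0$ and $\hat\omega\ne0$ on $\{A^{-1}\le|u|\le A\}$. Put $\omega_k(u)=2^k\omega(2^ku)$, and let $Q_k$ be convolution with $\prod_i\omega_{k_i}(x_i)$. For an array $G$ let $\mathcal V(G)=V_\rho((Q_kG_k)_k)$.

\subsection{Comparison with martingales}
Following the idea of \cite{JSW}, we first show that
\begin{equation}\label{LP}
\|\mathcal V(G)\|_{L^P(w)}\lesssim\|G\|_{L^P(w;\ell^2)},\qquad1<P<\infty,\quad w\in A_P .
\end{equation}
By (E1) we may take $P=2$. In one variable,
\begin{equation}\label{compare}
\omega_n*G_n=D_n\Big(\sum_k\omega_k*G_k\Big)+R_nG-R_{n-1}G,
\end{equation}
where
\[
R_nG=\sum_{k\le n}(I-E_n)(\omega_k*G_k)-\sum_{k>n}E_n(\omega_k*G_k).
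\]
A term with $k\le n$ is $O(2^{k-n}MG_k)$. A term with $k>n$ involves only the values of $G_k$ within $O(2^{-k})$ of the endpoints of a dyadic interval of length $2^{-n}$. It is therefore $O(2^{(n-k)(1-1/t)}M(|G_k|^t)^{1/t})$, and we choose $t>1$ with $w\in A_{2/t}$. Thus $R$ is bounded on $L^2(w;\ell^2)$. The map $G\mapsto\sum\omega_k*G_k$ is bounded from $L^2(w;\ell^2)$ to $L^2(w)$ by the weighted Littlewood--Paley inequality.

Use \eqref{compare} in each variable. Then $(Q_kG_k)$ is a sum over $I\subset\{1,\dots,d\}$ of arrays that are mixed differences, in $k_I$, of $D_{k_{I^c}}u_{k_I}$, where
\[
\sum_{k_I}\|u_{k_I}\|^2_{L^2(w)}\lesssim\|G\|^2_{L^2(w;\ell^2)} .
\]
The sum of such an array over a box $R_I\times R_{I^c}$ is an alternating sum over the vertices of $R_I$. Disjoint boxes that have a given vertex in a given position have disjoint factors $R_{I^c}$. So the variation is $\lesssim(\sum_{k_I}V_\rho(u_{k_I})^2)^{1/2}$, where $V_\rho$ is the martingale variation in the variables $I^c$. Proposition \ref{martprop} now gives \eqref{LP}.

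\subsection{Small exponents}
We use the atomic argument of product Hardy space theory \cite{CF}. Write $F_k=Q_kG_k$, where $G_k$ is the convolution of $F_k$ with a dilate of a fixed Schwartz function. Let $G_k^*(x)$ be the supremum of $|G_k|$ on the dyadic rectangle with sides $2^{-k_i}$ that contains $x$, and put $S=(\sum_k|G_k^*|^2)^{1/2}$. Peetre's inequality gives $G^*_k\lesssim M(|F_k|^\delta)^{1/\delta}$ for every $\delta>0$. With $\delta$ small, the Fefferman--Stein inequality bounds $\int Sw$ by the right side of \eqref{weighted}.

Let $U_n=\{S>2^n\}$. Let $G^n_k$ be the restriction of $G_k$ to the dyadic rectangles $Q$ with sides $2^{-k_i}$ for which
\[
|Q\cap U_n|>|Q|/2\ge|Q\cap U_{n+1}| .
\]
Then $G=\sum_nG^n$. For a small $c>0$, both $G^n$ and $\mathcal V(G^n)$ vanish outside $\tilde U_n=\{M1_{U_n}>c\}$, and $w(\tilde U_n)\lesssim w(U_n)$. Moreover
\[
|G^n_k|\le2M(G_k^*1_{\tilde U_n\setminus U_{n+1}}).
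\]
Choose $P>1$ with $w\in A_P$. Then $\|G^n\|_{L^P(w;\ell^2)}\lesssim2^nw(U_n)^{1/P}$, so \eqref{LP} and H\"older's inequality give $\int\mathcal V(G^n)w\lesssim2^nw(U_n)$. Summing in $n$ proves \eqref{weighted}.\qed

\subsection{Two consequences}
We apply \eqref{weighted} with some variables frozen, and then use (E2) twice.

\begin{corollary}\label{vv}
Let $F^{\alpha\beta}=(F^{\alpha\beta}_k)_{k\in\Z^I}$ be arrays of functions on $\R^d$ that are lacunary in the directions $I$. For $\rho>2$ and $0<s<\infty$,
\[
\Big\|\sum_\alpha\Big(\sum_\beta V_\rho(F^{\alpha\beta})^2\Big)^{1/2}\Big\|_s\lesssim\Big\|\sum_\alpha\Big(\sum_{\beta,k}|F^{\alpha\beta}_k|^2\Big)^{1/2}\Big\|_s .
\]
\end{corollary}

\begin{corollary}\label{sub}
Let $1<p<\infty$ and $1<q<2$. There is $\tilde q<2$ such that, for every bump family that is lacunary in all directions,
\[
\|V_{\tilde q}((\Theta_kf)_k)\|_p\lesssim\|f\|_{p,q}.
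\]
\end{corollary}

\begin{proof}
Fix a measurable choice of finitely many disjoint boxes $R_\nu(x)$, and consider the linear map
\[
(u_k)_k\longmapsto\Big(\sum_{k\in R_\nu(x)}\Theta_ku_k(x)\Big)_\nu .
\]
It is bounded on $L^1(\ell^1)$. By Theorem \ref{var} it maps $L^P(\ell^2)$ to $L^P(\ell^\rho)$ for $1<P<\infty$ and $\rho>2$. Choose $0<\theta<1/p$ with $(1+\theta)/2\le1/q$, and define $P$ by $1/p=\theta+(1-\theta)/P$. Complex interpolation shows that the map is bounded from $L^p(\ell^q)$ to $L^p(\ell^{\tilde q})$, where $1/\tilde q=\theta+(1-\theta)/\rho$. For $\rho$ close to $2$ we have $\tilde q<2$. Now take $u_k=\sum_{|k'-k|\le C}\Delta_{k'}f$, so that $\Theta_ku_k=\Theta_kf$.
\end{proof}

\section{Proof of Theorem \ref{tensor}}\label{sectensor}

\subsection{Reduction of the symbols}
\begin{lemma}\label{model}
Off the coordinate hyperplanes, a flag symbol \eqref{flag} equals
\[
\sum_\nu\gamma_\nu\sum_{k\in\Gamma_\nu}\prod_{l=1}^n\theta^{\nu,l}_{k^l}(2^{-k^l}\xi^l).
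\]
Here the $\theta^{\nu,l}_k$ are supported in a fixed annulus and have $C^2$ norm at most one, $\Gamma_\nu$ is $\kappa_\nu$-ordered, and $\sum_\nu|\gamma_\nu|^t\kappa_\nu^A<\infty$ for all $t,A>0$.
\end{lemma}

\begin{proof}
Two bumps in the same variable have disjoint supports unless their scales differ by $O(1)$. So the symbols with such an expansion are closed under products, and it suffices to treat one factor $m_S$. For each variable outside $S$ we insert $1=\sum_k\hat\psi(2^{-k}\xi^l)$.

By a partition of unity we may fix $l\in S$ and assume that $|\xi^{l'}|\lesssim|\xi^l|$ for all $l'\in S$. Localize to $|\xi^l|\sim2^k$ and expand in Fourier series. This gives a rapidly convergent sum of symbols
\[
\sum_k\theta_k(2^{-k}\xi^l)\prod_{l'\in S\setminus\{l\}}\phi_{l'}(2^{-k}\xi^{l'}),
\]
where the $\phi_{l'}$ are smooth and supported in a fixed interval. For $u\ne0$,
\[
\phi(u)=\phi(0)\sum_{e\ge0}\hat\psi(2^eu)+\sum_{e\ge-C}2^{-e}\theta^e(2^eu),
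\]
where $\theta^e(v)=2^e(\phi-\phi(0)\hat\varphi)(2^{-e}v)\,\hat\psi(v)$ is bounded in $C^2$ uniformly in $e$. The first sum gives the condition $k^{l'}\le k^l$. The second gives $k^{l'}=k^l-e$ with weight $2^{-e}$.
\end{proof}

\subsection{The $L^r$ estimate}
Apply Lemma \ref{model} to each of $m^1,\dots,m^d$. Then $T_m$ is a rapidly convergent sum of operators
\[
\sum_{(k_i^1,\dots,k_i^n)\in\Gamma_i,\ 1\le i\le d}\ \prod_{l=1}^n\Theta^l_{k^l}f_l ,
\]
where the bump families are lacunary in all directions and the $\Gamma_i$ are $\kappa$-ordered. For $l\ge2$ take $q_l<2$ from Corollary \ref{sub}. Choose $q_1>2$ so that $1/q_1+1/q_l>1$ for all $l\ge2$. By Lemma \ref{young} the operator is bounded pointwise by
\[
C\kappa^{nd}\prod_lV_{q_l}((\Theta_k^lf_l)_k).
\]
We use H\"older's inequality, Theorem \ref{var} and \eqref{hybrid} for $f_1$, and Corollary \ref{sub} for the other functions. The decay of the coefficients absorbs $\kappa^{nd}$.\qed

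\section{Proof of Theorem \ref{nonprod}}\label{secnp}

The failure for $q\geq2$ is shown in Appendix \ref{appA}. Let $q<2$ and $\|m_1\|_{\mathcal F_q}=1$, and choose $\rho>2$ with $1/\rho+1/q>1$. As in \cite{MT,LPZ}, we take a square function in the outer scales. The sum over the inner scales is then estimated by Young's inequality.

\subsection{Reduction of the symbols}
Almost everywhere,
\[
m_1=\sum_{j,k}\mu_{j,k}(2^{-j}\xi,2^{-k}\eta,2^{-k}\zeta).
\]
Split $\Psi(v,w)$ into $\Psi\hat\varphi(2^5w)$, $\Psi\hat\varphi(2^5v)$ and the rest, on whose support $|v|\sim|w|\sim1$. In each direction fix one of these three pieces, and let $\cH$ be the set of directions where the last one is chosen. In each direction also fix one of the following alternatives:
\begin{itemize}
\item[$\cN$:] $j_i-k_i\ge10$;
\item[$\cC$:] $j_i-k_i$ equals a given integer in $(-10,10)$;
\item[$\cL$:] $j_i-k_i=-10$.
\end{itemize}
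The same letters denote the corresponding sets of directions. For $i\notin\cN$ the indices $j_i$ and $k_i$ determine each other. Since $\mu_{j,k}=0$ for large $k_i$, restricting $k_i$ to such a half-line or to a single value does not increase $V_q(\nabla\mu_{j,\cdot})$.

Expand the pieces of $\mu_{j,k}$ and of $m_2(2^k\eta,2^k\zeta)$ in Fourier series, with slightly larger cutoffs. We are reduced to operators
\[
T=\sum_jT_j,\qquad T_j=f_j\sum_{k_\cN}a_{j,k}\,b_k\,g_kh_k ,
\]
where $|b_k|\le1$ and the array $k_\cN\mapsto a_{j,k}$ satisfies $V_q(\nabla a_{j,\cdot})\le1$. Here $f_j$, $g_k$, $h_k$ are obtained from $f,g,h$ by bump families. Their $C^2$ bounds grow polynomially in the Fourier index, and the coefficients decay like its $-L$th power. So it suffices to bound one such $T$, with a constant polynomial in the $C^2$ bounds. The supports show the following.
\begin{itemize}
\item[(i)] The family $f_j$ is lacunary in the directions $\cN\cup\cC$.
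\item[(ii)] In each direction one of $g_k,h_k$ is lacunary. In the directions $\cH$ both are, and in the other directions the product $g_kh_k$ is.
\item[(iii)] The array $T_j$ is lacunary in the directions $\cN\cup(\cL\setminus\cH)$.
\end{itemize}

\subsection{The $L^r$ estimate}
By (iii) and Corollary \ref{vv},
\[
\|T\|_r\lesssim\Big\|\sum_{j_{\cL\cap\cH}}\sum_{j_\cC}\Big(\sum_{j_\cN,\,j_{\cL\setminus\cH}}|T_j|^2\Big)^{1/2}\Big\|_r .
\]
In the directions $\cN$ we have $a_{j,k}=\sum_{l\ge k}(\nabla a_{j,\cdot})_l$. So Lemma \ref{young} with $n=2$ gives
\[
|T_j|\lesssim|f_j|\,U,\qquad U=V_\rho\big(k_\cN\mapsto b_kg_kh_k\big),
\]
and $U$ does not depend on $j_\cN$. By the Cauchy--Schwarz inequality in $j_\cC$, the function inside the norm is at most a constant times
\[
\Big(\sum_{j_\cN,\,j_\cC}\sup_{j_\cL}|f_j|^2\Big)^{1/2}\cdot\sum_{k_{\cL\cap\cH}}\Big(\sum_{k_\cC,\,k_{\cL\setminus\cH}}U^2\Big)^{1/2}.
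\]
The first factor has $L^{p_1}$ norm $\lesssim\|f\|_{p_1}$, by (i) and \eqref{hybrid}.

For the second factor put $I=\cH\setminus\cC$ and $1/s=1/p_2+1/p_3$. By \eqref{slice} in the directions $\cN\cap\cH$ and Minkowski's inequality, it is at most
\[
\sum_{k_I}\Big(\sum_{k_\cC,\,k_{\cL\setminus\cH}}V_\rho\big(k_{\cN\setminus\cH}\mapsto b_kg_kh_k\big)^2\Big)^{1/2}.
\]
By (ii) and Corollary \ref{vv}, the $L^s$ norm of this is controlled by that of
\[
\sum_{k_I}\Big(\sum_{k_{I^c}}|g_kh_k|^2\Big)^{1/2}.
\]
Write $I^c$ as a disjoint union $I_g\cup I_h$, with $g_k$ lacunary in $I_g$ and $h_k$ lacunary in $I_h$. The last expression is at most
\[
\Big(\sum_{k_I,\,k_{I_g}}\sup_{k_{I_h}}|g_k|^2\Big)^{1/2}\Big(\sum_{k_I,\,k_{I_h}}\sup_{k_{I_g}}|h_k|^2\Big)^{1/2}.
\]
Now \eqref{hybrid} and H\"older's inequality give \eqref{np}.\qed

\section{Proof of Theorem \ref{cross}}\label{seccross}

Let $\sigma(u,v,w)$ be smooth and homogeneous of degree zero, equal to $1$ for $|v|+|w|\le2^{-21}|u|$ and to $0$ for $|v|+|w|\ge2^{-20}|u|$. Put $\sigma_1=\sigma(\xi_1,\eta_1,\zeta_1)$ and $\sigma_2=\sigma(\zeta_2,\xi_2,\eta_2)$. Then
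\[
m=\big(m_1(1-\sigma_1)b\big)\,c+\big(m_1\sigma_1(1-\sigma_2)c\big)\,b+(m_1\sigma_1\sigma_2)\,bc .
\]
The three symbols in parentheses belong to $\BM$. Theorem \ref{nonprod} handles the second term, and also the first once $f$ and $h$ are interchanged. This is enough for these terms, because $\|g\|_{p_2}\lesssim\|g\|_{p_2,q}$.

In the last term, localize to $|\xi_1|\sim2^{j_1}$ and $|\zeta_2|\sim2^{j_2}$, and expand $m_1\sigma_1\sigma_2$ in Fourier series. We are reduced to
\[
\sum_{j\in\Z^2}a_jT_j,\qquad T_j=T_{bc}\big(Q^1_{j_1}P^2_{j_2}f,\ P^1_{j_1}P^2_{j_2}g,\ P^1_{j_1}Q^2_{j_2}h\big),
\]
with $|a_j|\le1$. Here $Q^i_t$ is a lacunary bump at scale $2^t$ in the variable $x_i$. Each $P^i_t$ is a bump supported in $|\xi_i|\le2^{t-10}$, not necessarily the same at each occurrence. The array $T_j$ is lacunary in both directions, so by Theorem \ref{var} it suffices to estimate $(\sum_j|T_j|^2)^{1/2}$.

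By Lemma \ref{model} we may replace $T_{bc}(f,g,h)$ by
\[
\sum_{(k_1,l_1)\in\Gamma_1,\ (k_2,l_2)\in\Gamma_2}\Theta_kg\cdot\Theta'_{l_1}h\cdot\Theta''_{l_2}f ,
\]
where all three families are lacunary, $\Theta'$ acts only in $x_1$ and $\Theta''$ acts only in $x_2$. Take $\tilde q<2$ from Corollary \ref{sub}, and choose $\rho>2$ with $1/\rho+1/\tilde q>1$. The last two factors form a tensor product in $(l_1,l_2)$. So Lemma \ref{young} with $n=2$ bounds the sum by a constant times $V_{\tilde q}(\Theta g)V_\rho(\Theta'h)V_\rho(\Theta''f)$. The variation norms are seminorms, and the operators $P$ are convolutions dominated by $M$. Hence
\[
|T_j|\lesssim M\big(V_\rho(\Theta''Q^1_{j_1}f)\big)\,M\big(V_{\tilde q}(\Theta g)\big)\,M\big(V_\rho(\Theta'Q^2_{j_2}h)\big).
\]
The sum of the squares over $j$ now factors. The middle factor has $L^{p_2}$ norm $\lesssim\|g\|_{p_2,q}$ by Corollary \ref{sub}. The Fefferman--Stein inequality, Corollary \ref{vv} and \eqref{hybrid} give
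\[
\Big\|\Big(\sum_{j_1}M\big(V_\rho(\Theta''Q^1_{j_1}f)\big)^2\Big)^{1/2}\Big\|_{p_1}\lesssim\|f\|_{p_1},
\]
and the same holds for $h$. H\"older's inequality completes the proof.\qed

\appendix
\section{}\label{appA}

We show that \eqref{np} fails for $q=2$, and hence for $q\geq2$. It suffices to take $d=1$, since we may then use symbols independent of the other variables and functions of tensor product form. We choose the coefficients separately on each small interval, as in \cite{GK}.

Fix a Schwartz function $\phi$ with spectrum in $[-1,1]$ and $|\phi|\ge1$ on $[0,1]$. Fix a smooth $\beta$ supported in $[1/2,2]$ and equal to $1$ on $[3/4,3/2]$. Partition $[0,1]$ into finitely many short intervals $E_\theta$, labeled by points $\theta\in E_\theta$. Choose band-limited Schwartz functions $u_\theta$ very close to $1_{E_\theta}$, in measure and in the Lebesgue norms involved. Then choose very large, widely separated integers $j_\theta$, and put
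\begin{equation}\label{U}
U(x)=\sum_\theta e^{2\pi i2^{j_\theta}x}u_\theta(x).
\end{equation}
The norms of $U$ that we use are at most $2$.

For independent uniform unimodular random variables $z_1,\dots,z_N$, the ratio $V_2((z_\nu)_\nu)/\sqrt N$ tends to infinity in probability \cite{Qi}. So, given $A$, we can choose $N$ and widely separated large integers $k_1<\dots<k_N$ such that $e_\nu(x)=e^{2\pi i2^{k_\nu}x}$ satisfies
\[
V_2((e_\nu(x))_\nu)\ge A\sqrt N
\]
on at least half of $[0,1]$. We make this choice before choosing the $E_\theta$.

For each $\theta$ take a family of intervals $I$ that attains $V_2((e_\nu(\theta))_\nu)$, and let $(\alpha_I)$ be the unit vector in $\ell^2$ dual to $(\sum_{\nu\in I}e_\nu(\theta))_I$. Let $a_{\theta,k}=\alpha_I$ if $k$ is within distance $2$ of the convex hull of $\{k_\nu:\nu\in I\}$, and let $a_{\theta,k}=0$ if there is no such $I$. Then $V_2(\nabla a_{\theta,\cdot})\le2$, so
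\[
m_1=\sum_\theta\beta(2^{-j_\theta}\xi)\sum_ka_{\theta,k}\Psi(2^{-k}\eta,2^{-k}\zeta)
\]
has $\|m_1\|_{\mathcal F_2}\lesssim1$. Take $f=U$, $g=\phi\sum_\nu e_\nu$ and $h=\phi$. Then $\|g\|_{p_2}\lesssim\sqrt N$ and
\[
T_{m_1}(f,g,h)=\phi^2\sum_\theta e^{2\pi i2^{j_\theta}x}u_\theta\sum_\nu a_{\theta,k_\nu}e_\nu .
\]
If the $E_\theta$ are short enough and the $u_\theta$ are close enough to $1_{E_\theta}$, this is $\gtrsim A\sqrt N$ in modulus on a quarter of $[0,1]$. Since $A$ is arbitrary, \eqref{np} fails.

\section{}\label{appB}

We prove Proposition \ref{counter}. Keep $\phi$, $\beta$ and $U$ from Appendix \ref{appA}, and now put $e_\nu(t)=e^{2\pi i100^\nu t}$ for $1\le\nu\le N$.

\smallskip
(a) Let
\begin{align*}
m_3&=\sum_{\theta,\nu}e_\nu(-\theta)\,\beta(2^{-j_\theta}\xi_1)\hat\varphi(2^{-j_\theta}\eta_1)\,\hat\varphi(100^{-\nu}\xi_2)\beta(100^{-\nu}\eta_2),\\
m_4&=\sum_{\theta,\nu}e_\nu(-\theta)\,\beta(100^{-\nu}\eta_1)\hat\varphi(100^{-\nu}\zeta_1)\,\hat\varphi(2^{-j_\theta}\eta_2)\beta(2^{-j_\theta}\zeta_2).
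\end{align*}
In each sum the terms have disjoint supports, so these symbols are bounded in $\BM$. Take $f=U\otimes\phi$, $h=\phi\otimes U$ and $g=\sum_\nu(\phi e_\nu)\otimes(\phi e_\nu)$. Then $\|g\|_{p_2,q}\lesssim N^{1/q}$. On $E_\theta\times E_{\theta'}$, up to errors as small in measure as we wish, the output has modulus
\[
|\phi(x_1)\phi(x_2)|^2\Big|\sum_\nu e_\nu(x_1-\theta)e_\nu(x_2-\theta')\Big| .
\]
This is at least $N/2$ if the intervals are short enough. So \eqref{cr} fails for $q>1$.

\smallskip
(b) This is a version of Menshov's example. Let $b$ be smooth and homogeneous of degree zero, with $b(\eta,\zeta)=1$ for $|\eta|\le|\zeta|$ and $b(\eta,\zeta)=0$ for $|\eta|\ge2|\zeta|$. Let $0\le v_\nu\le1$ be smooth, supported in $((\nu-1)/N,\nu/N)$, and equal to $1$ on the middle half of this interval. Put
\begin{gather*}
f=\phi(x_1)\sum_\nu e_\nu(-x_1)v_\nu(x_2),\qquad g=\phi(x_1)\sum_\nu e_\nu(x_1)v_\nu(x_2),\\
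h=\phi(x_1)\sum_\nu e_\nu(10x_1)v_\nu(x_2).
\end{gather*}
All three are bounded by $|\phi(x_1)|1_{[0,1]}(x_2)$. The symbol $b$ keeps the $\nu$th term of $g$ against the $\nu'$th term of $h$ exactly when $\nu\le\nu'$. With $H$ the Hilbert transform, the output is therefore a unimodular constant times
\[
\phi(x_1)^3\sum_{\nu'}e_{\nu'}(10x_1)\,v_{\nu'}(x_2)\,H\Big(\sum_{\nu\le\nu'}v_\nu^2\Big)(x_2).
\]
On the middle half of the $\nu'$th interval the last factor is at least $c\log\nu'-C$ in modulus. So the $L^r$ norm of the output is $\gtrsim\log N$ for large $N$.\qed

\end{document}
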